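# Branch points of Bernoulli free boundaries and the Signorini problem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the plane, (quasi-)conformal maps reduce the branch points of Bernoulli type problems to the harmonic thin-obstacle (Signorini) problem. We prove an asymptotic form of this reduction in every dimension, for nonlinear thin-obstacle problems, for the one-phase problem with geometric constraint and for the two-phase problem. At a branch point of finite order, the solution agrees with an exact Signorini solution up to an error of strictly higher order. Conversely, every Signorini solution with a degenerate contact point arises in this way, in the Bernoulli case from an energy minimizer. No uniqueness or nondegeneracy of blow-ups is assumed. In particular, in dimension $d\ge3$ there are minimizers whose free boundaries separate at an order which is neither an integer nor a half-integer.

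## 1. Introduction

We study the behavior at branch points of three free boundary problems in $\mathbb R^d$, $d\ge2$. The model is the two-phase Bernoulli problem, associated with the functional

$$J(u)=\int|\nabla u|^2\,dx+\lambda_+|\{u>0\}|+\lambda_-|\{u<0\}|,\qquad\lambda_\pm>0 .$$

Where the two phases meet, their boundaries are $C^{1,\alpha}$ graphs [DSV1]. This does not tell us how the graphs separate.

For $d=2$, De Philippis, Spolaor and Velichkov [DSV2] answered this question by reducing it to the harmonic thin-obstacle problem. They used Stoïlow's factorization and a conformal hodograph transform. Reversing the transform, they also built cusps of each order $2n-\frac12$. Ferreri, Spolaor and Velichkov later proved that planar two-phase branch points are always isolated [FSV2].

In higher dimension the same three authors proved the almost-monotonicity of a frequency function for the constrained one-phase problem [FSV1]. It shows that blow-ups along subsequences are homogeneous Signorini solutions, and that the branch set has dimension at most $d-2$. Such an argument does not produce one linear solution that describes the branch point at all scales. Nor does it tell which linear solutions occur. To our knowledge, the known examples with a prescribed branching order are the planar ones and their cylindrical extensions.

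Here we establish both directions of the correspondence in every dimension. We write $x=(x',x_d)$, $B_r^+=B_r\cap\{x_d>0\}$ and $B_r'=B_r\cap\{x_d=0\}$. A *Signorini solution* is a function $v$ such that

$$\Delta v=0\ \text{ in }B_r^+,\qquad v\ge0,\quad\partial_dv\le0,\quad v\,\partial_dv=0\ \text{ on }B_r' .$$

The *order* of a function $h$ at the origin is $\operatorname{ord}h:=\sup\{s:h=O(|x|^s)\}$. We denote by $\Lambda_d$ the set of degrees $\kappa>1$ of nonzero homogeneous Signorini solutions.

The difficulty is that, for $d\ge3$, the homogeneous solutions are not classified and their contact sets may be singular. Moreover, we cannot assume that blow-ups are unique. The key observation is that the linearizations at all homogeneous solutions of a given degree share a spectral gap just below every integer (Lemma 2.2). The nonlinear terms decay fast enough to reach the first of these gaps.

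We conclude by a Lyapunov–Perron argument. It is related to the shadowing of asymptotic pseudo-orbits [BH] and to the construction of minimal surfaces asymptotic to a given cone [CHS]. For branched minimal surfaces with higher dimensional profiles, see [FMM].

### 1.1. Non-linear thin-obstacle problem

Let $\mathcal F$ be of class $C^{2,1}$, with $\nabla\mathcal F(0)=0$ and $\nabla^2\mathcal F(0)=\mathrm{Id}$. We consider solutions $U\in C^1(B_r^+\cup B_r')$ of

$$\operatorname{div}\nabla\mathcal F(\nabla U)=0\ \text{ in }B_r^+,\qquad U\ge0,\quad\mathcal F_d(\nabla U)\le0,\quad U\mathcal F_d(\nabla U)=0\ \text{ on }B_r', \tag{1.1}$$

where $\mathcal F_d=\partial\mathcal F/\partial p_d$.

**Theorem 1.1** (Non-linear thin-obstacle). *Let $d\ge2$.*

*(a) Let $U$ solve (1.1), with $U(0)=|\nabla U(0)|=0$ and $U\not\equiv0$ in every neighborhood of $0$. Then $\kappa:=\operatorname{ord}U$ is finite and belongs to $\Lambda_d$. For every $\mu\in(\kappa,\lfloor2\kappa-1\rfloor)$ there are a Signorini solution $v$ of order $\kappa$ and $\delta>0$ such that*

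$$U-v=O(|x|^\mu),\qquad\nabla U-\nabla v=O(|x|^{\kappa-1+\delta}). \tag{1.2}$$

*(b) Conversely, let $v$ be a Signorini solution of order $\kappa\in(1,\infty)$ and let $\mu\in(\kappa,\lfloor2\kappa-1\rfloor)$. Then there is a solution $U$ of (1.1), in some half-ball, which satisfies (1.2).*

The interval for $\mu$ is nonempty, because $\Lambda_d\cap(1,2)=\{3/2\}$.

**Remark 1.2.** We will see that the $L^2$ norm of $v(r\,\cdot)$ on the unit half-sphere is $r^{\kappa+o(1)}$. Hence $U$ and $v$ have exactly the same normalized blow-ups. So, for each $d$ and $\kappa$, uniqueness of blow-ups for (1.1) is equivalent to uniqueness of blow-ups for the Signorini problem.

### 1.2. One-phase problem with geometric constraint

Next let $u\ge0$ vanish in $\{x_d\le0\}$ and solve

$$\Delta u=0\ \text{ in }\{u>0\},\qquad|\nabla u|\ge1\ \text{ on }\partial\{u>0\},\qquad|\nabla u|=1\ \text{ on }\partial\{u>0\}\cap\{x_d>0\}. \tag{1.3}$$

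Suppose that $0\in\partial\{u>0\}$. By [CS], near the origin $\{u>0\}=\{x_d>f(x')\}$ with $f\ge0$, and both $f$ and $u$ are $C^{1,\alpha}$ up to the boundary. Set $\sigma(x'):=|\nabla u|^2(x',f(x'))-1$. Every branch point satisfies $f=\sigma=0$.

**Theorem 1.3** (One-phase problem). *Let $d\ge2$.*

*(a) Suppose that $f(0)=\sigma(0)=0$ and that $u\not\equiv x_d^+$ in every neighborhood of $0$. Then $\kappa:=\min\{\operatorname{ord}f,\,1+\operatorname{ord}\sigma\}$ is finite and belongs to $\Lambda_d$. For every $\mu\in(\kappa,\lfloor2\kappa-1\rfloor)$ there are a Signorini solution $v$ of order $\kappa$ and $\delta>0$ such that*

$$f=v(x',0)+O(|x'|^\mu),\qquad\sigma=-2\,\partial_dv(x',0)+O(|x'|^{\kappa-1+\delta}). \tag{1.4}$$

*(b) Conversely, let $v$ be a Signorini solution of order $\kappa\in(1,\infty)$ and let $\mu$ be as above. Then (1.4) holds for some solution $u$ of (1.3). In a ball around $0$, this $u$ minimizes $\int|\nabla u|^2+|\{u>0\}|$ among the nonnegative functions with the same trace that vanish in $\{x_d\le0\}$.*

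### 1.3. Two-phase problem

Finally, let $u$ be a minimizer of $J$, or a viscosity solution of the associated problem, and let $0\in\partial\{u>0\}\cap\partial\{u<0\}$. By [DSV1], after a rotation, near the origin

$$\{u>0\}=\{x_d>f_+(x')\},\qquad\{u<0\}=\{x_d<f_-(x')\},$$

with $f_+\ge f_-$ and $f_\pm(0)=|\nabla f_\pm(0)|=0$. In each phase $u$ is harmonic and $C^{1,\alpha}$ up to the boundary. The free boundary conditions can be written as

$$\sigma(x'):=|\nabla u|^2(x',f_+(x'))-\lambda_+=|\nabla u|^2(x',f_-(x'))-\lambda_-\ge0,\qquad\sigma\,(f_+-f_-)=0, \tag{1.5}$$

each gradient being taken from its own phase. The origin is a *branch point* if $f_+\not\equiv f_-$ in each of its neighborhoods, and then $\sigma(0)=0$. We put $\lambda=\lambda_++\lambda_-$ and $\lambda_*=\lambda_+\lambda_-/\lambda$.

**Theorem 1.4** (Two-phase problem). *Let $d\ge2$ and $\lambda_\pm>0$.*

*(a) Suppose that $\sigma(0)=0$ and that $\kappa:=\min\{\operatorname{ord}(f_+-f_-),\,1+\operatorname{ord}\sigma\}$ is finite. Then $\kappa\in\Lambda_d$. For every $\mu\in(\kappa,\lfloor\kappa\rfloor+1)$ there are a polynomial $p$, a Signorini solution $v$ of order $\kappa$ and $\delta>0$ such that*

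$$f_\pm=p\pm\frac{\lambda_\mp}{\lambda}\,v(x',0)+O(|x'|^\mu),\qquad\sigma=-2\lambda_*\,\partial_dv(x',0)+O(|x'|^{\kappa-1+\delta}). \tag{1.6}$$

*(b) Conversely, let $v$ be a Signorini solution of order $\kappa\in(1,\infty)$, let $p$ be analytic with $p(0)=|\nabla p(0)|=0$, and let $\mu$ be as above. Then (1.6) holds for some minimizer of $J$ in a ball around $0$.*

Finiteness of the order is a hypothesis in Theorem 1.4 (a), while it is a conclusion in Theorems 1.1 and 1.3.

These theorems transfer pointwise information from the linear problem to the nonlinear ones. We state two consequences for the two-phase problem; the other two problems have the same ones.

**Corollary 1.5** (Branching orders). *The finite orders that occur for minimizers of $J$ are exactly the elements of $\Lambda_d$. None of them lies in an interval $(2n,2n+1)$, $n\in\mathbb N$. If $d\ge3$, infinitely many of them lie outside $\frac12\mathbb N$, and these are attained at branch points.*

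**Corollary 1.6** (Unique profiles). *In Theorem 1.4 (a), suppose that $\kappa$ is an integer or $3/2$. Then there is a unique nonzero $\kappa$-homogeneous Signorini solution $\varphi$ such that*

$$f_+-f_-=\varphi(x',0)+o(|x'|^\kappa),\qquad\sigma=-2\lambda_*\partial_d\varphi(x',0)+o(|x'|^{\kappa-1}).$$

## 2. The harmonic thin-obstacle problem

### 2.1. Notation and known results

Let $S=\partial B_1\cap\{x_d>0\}$, and let $\|\cdot\|$ be the norm of $L^2(S)$. We use the following facts about Signorini solutions $v,\tilde v$ in $B_1^+$.

- **(S1)** [AC] For $r<1$, $\|v\|_{C^{1,1/2}(B_r^+)}\le C_r\|v\|_{L^2(B_1^+)}$.
- **(S2)** [ACS] If $v\not\equiv0$, then $\log\|v(r\,\cdot)\|$ is a finite convex function of $\log r$. It is affine only if $v$ is homogeneous. Moreover $\Lambda_d\cap(1,2)=\{3/2\}$.
- **(S3)** [FoSp] The relative boundary of $\{v=0\}\cap B_1'$ has locally finite $\mathcal H^{d-2}$ measure.
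- **(S4)** The even extension of $(v-\tilde v)^+$ is subharmonic. Indeed, where $v>\tilde v$, the extension of $v$ is harmonic and that of $\tilde v$ is superharmonic.

Let $\mathcal A\subset L^2(S)$ be the cone of traces of the $H^1(B_1^+)$ functions that are nonnegative on $B_1'$. For $a\in\mathcal A$, let $v_a$ be the Signorini solution with trace $a$, and put

$$Ra:=v_a(\cdot/2)|_S .$$

The map $R:\mathcal A\to\mathcal A$ is positively $1$-homogeneous. By (S4) and (S2),

$$\|Ra-Ra'\|\le\|a-a'\|,\qquad\|Ra\|^2\le\|a\|\,\|R^2a\|. \tag{2.1}$$

By (S1), $R$ maps bounded sets into compact subsets of $\mathcal A$. For $\kappa\in\Lambda_d$, let $\mathcal K_\kappa$ be the set of $\kappa$-homogeneous solutions with $\|\varphi\|=1$, identified with their traces. It is compact, since $R\varphi=2^{-\kappa}\varphi$ on it.

### 2.2. Linearization at a homogeneous solution

For $\varphi\in\mathcal K_\kappa$, we split $\{x_d=0\}$ into the relatively open cones

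$$D_\varphi=\{\partial_d\varphi<0\},\qquad N_\varphi=\{\varphi>0\}$$

and a closed remainder $Z_\varphi$. In the interior of the contact set, $\partial_d\varphi$ is analytic by odd reflection, and it does not vanish on any open subset. Together with (S3), this shows that $Z_\varphi$ has $\sigma$-finite $\mathcal H^{d-2}$ measure. Hence $Z_\varphi$ has zero $H^1$-capacity.

Consider the spherical Dirichlet energy on the space of $\psi\in H^1(S)$ whose trace vanishes a.e. on $D_\varphi\cap\partial S$. Let $(\psi_j)$ be an orthonormal basis of eigenfunctions. We write the eigenvalues as $\nu_j(\nu_j+d-2)$, with $0\le\nu_1\le\nu_2\le\dots$, and call the $\nu_j$ the *exponents* of $\varphi$. Define a compact self-adjoint operator on $L^2(S)$ by $T_\varphi\psi_j=2^{-\nu_j}\psi_j$.

The next lemma says that $T_\varphi$ is the differential of $R$ at $\varphi$. The differentiability of variational inequalities goes back to Mignot [M].

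**Lemma 2.1.** *The map $\varphi\mapsto T_\varphi$ is continuous on $\mathcal K_\kappa$ in operator norm. For every $\eta>0$ there is $\delta>0$ such that*

$$\|Ra-Ra'-T_\varphi(a-a')\|\le\eta\|a-a'\| \tag{2.2}$$

*whenever $\varphi\in\mathcal K_\kappa$ and $a,a'\in\mathcal A$ are within distance $\delta$ of $\varphi$.*

*Proof.* Fix $\varphi$ and let $a_n\ne a_n'$ both tend to $\varphi$. Set

$$h_n=\frac{a_n-a_n'}{\|a_n-a_n'\|},\qquad z_n=\frac{v_{a_n}-v_{a_n'}}{\|a_n-a_n'\|}.$$

By (S4), $\|z_n(r\,\cdot)\|\le1$ for all $r$. By Caccioppoli's inequality, $z_n$ is bounded in $H^1(B_r^+)$ for $r<1$. Along a subsequence, $h_n\rightharpoonup h$ in $L^2(S)$, and $z_n\rightharpoonup z$ in $L^2(B_1^+)$ and in each $H^1(B_r^+)$.

By (S1), $v_{a_n}$ and $v_{a_n'}$ converge to $\varphi$ locally in $C^1$. So, for large $n$, $z_n=0$ on any given compact subset of $D_\varphi\cap B_1$, and $\partial_dz_n=0$ on any given compact subset of $N_\varphi\cap B_1$. Thus $z=0$ on $D_\varphi$. Moreover $\int\nabla z\cdot\nabla\zeta=0$ for each $\zeta\in H^1$ that vanishes near $S$, on $D_\varphi$, and near $Z_\varphi$. The last restriction can be dropped, as $Z_\varphi$ has zero capacity.

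Taking $\zeta=\chi(r)\psi_j(\theta)$ and using $\|z(r\,\cdot)\|\le1$, we find

$$z=\sum_jc_jr^{\nu_j}\psi_j,\qquad\sum_jc_j^2\le1 .$$

To identify the boundary values, let $\zeta$ be smooth, supported in $\{x_d>0\}$ and zero on $S$. Green's identity $\int_{B_1^+}z_n\Delta\zeta=\int_Sh_n\partial_r\zeta$ passes to the limit. It also holds for the pair $z$ and $\sum c_j\psi_j$. Hence $h=\sum c_j\psi_j$.

Therefore $z_n(\cdot/2)\to T_\varphi h$ strongly in $L^2(S)$. Since $T_\varphi$ is compact, also $T_\varphi h_n\to T_\varphi h$. This proves (2.2) with $\delta$ depending on $\varphi$.

Now let $\tilde\varphi\in\mathcal K_\kappa$ be within $\delta/2$ of $\varphi$. Apply (2.2) to $a=\tilde\varphi+th$ and $a'=\tilde\varphi$, with $h\in C_c^\infty(S)$, and let $t\to0$. We get $\|T_{\tilde\varphi}-T_\varphi\|\le\eta$. This gives the continuity. A finite covering of $\mathcal K_\kappa$ then makes $\delta$ uniform. ∎

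### 2.3. A spectral gap below every integer

**Lemma 2.2.** *Let $\kappa\in\Lambda_d$ and let $m\ge1$ be an integer. There is $\varepsilon_0\in(0,1)$ such that no $\varphi\in\mathcal K_\kappa$ has an exponent in $(m-\varepsilon_0,m)$.*

*Proof.* If $D_\varphi$ or $N_\varphi$ is empty, we have the pure Neumann or the pure Dirichlet problem on $S$, and all exponents are integers. Suppose that both sets are nonempty. We claim that no positive integer $m$ is an exponent.

The Neumann eigenfunctions with exponent $l$ are the homogeneous harmonic polynomials of degree $l$ that are even in $x_d$. The Dirichlet eigenfunctions with exponent $l+1$ are the odd ones of degree $l+1$. Through their Cauchy data, both spaces are isomorphic to the space of homogeneous polynomials of degree $l$ in $x'$.

Let $n$ be the dimension of the space of polynomials in $x'$ of degree at most $m-1$. Then both the $n$-th Dirichlet exponent and the $(n+1)$-th Neumann exponent equal $m$. The min-max principle gives

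$$\nu_n\le m\le\nu_{n+1}.$$

Suppose $\nu_{n+1}=m$. Choose $\psi\ne0$ in the span of $\psi_1,\dots,\psi_{n+1}$, orthogonal to the first $n$ Neumann eigenfunctions. Its Rayleigh quotient is both at most and at least $m(m+d-2)$. So $\psi$ is an even harmonic polynomial. Its trace vanishes on the open cone $D_\varphi$, hence $\psi=0$, a contradiction.

Suppose $\nu_n=m$. Choose $\psi\ne0$ in the span of the first $n$ Dirichlet eigenfunctions, orthogonal to $\psi_1,\dots,\psi_{n-1}$. In the same way, $\psi$ is both an odd harmonic polynomial and an eigenfunction of the mixed problem. So $\partial_d\psi=0$ on $N_\varphi$, and again $\psi=0$. The claim follows.

Now $\kappa$ is itself an exponent of $\varphi$, with eigenfunction $\varphi$. If $\kappa$ is an integer, the claim shows that all exponents of all $\varphi\in\mathcal K_\kappa$ are integers. Otherwise $D_\varphi$ and $N_\varphi$ are always nonempty, so $2^{-m}\notin\operatorname{spec}T_\varphi$ for all $\varphi\in\mathcal K_\kappa$. We conclude by Lemma 2.1 and compactness. ∎

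## 3. Perturbed thin-obstacle problems

To include the two-phase problem, we work with maps $z=(z_1,\dots,z_\ell)$, where $\ell\in\{1,2\}$. We say that $z\in H^1(B_r^+;\mathbb R^\ell)$ is a *solution with flux* $X\in L^2(B_r^+;\mathbb R^{\ell\times d})$ if $z_1\ge0$ on $B_r'$ and

$$\int_{B_r^+}X\cdot\nabla(\zeta-z)\ge0\qquad\text{whenever }\zeta=z\text{ on }rS\text{ and }\zeta_1\ge0\text{ on }B_r'. \tag{3.1}$$

We write $g:=X-\nabla z$ for the *defect*, and $z^{[k]}:=z(2^{-k}\cdot)|_S$.

A *model solution* is a solution with zero defect. Its first component is a Signorini solution, and its second one solves the Neumann problem. For $\ell=2$, we let $R$ and $T_\varphi$ act on the second component as the corresponding linear Neumann operator, whose eigenvalues are $2^{-l}$, $l=0,1,\dots$. We identify a scalar function $\varphi$ with $(\varphi,0)$. Lemmas 2.1 and 2.2 remain true.

### 3.1. Comparison and regularity

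**Lemma 3.1.** *Let $z$ solve (3.1), and let $V$ be the model solution with the same trace on $rS$. Then $\|\nabla(z-V)\|_{L^2}\le\|g\|_{L^2}$. Moreover, if $2^{-k}\le r$, then*

$$\|z^{[k+1]}-Rz^{[k]}\|\le C\,2^{-k}\Big(2^{kd}\int_{B^+_{2^{-k}}}|g|^2\Big)^{1/2}, \tag{3.2}$$

*and for every model solution $\tilde V$ and every component $i$,*

$$\sup_{B^+_{2^{-k-1}}}|z_i-\tilde V_i|\le C\|z_i^{[k]}-\tilde V_i^{[k]}\|+C\,2^{-k}\sup_{B^+_{2^{-k}}}|g| . \tag{3.3}$$

*Proof.* Test the inequalities for $z$ and $V$ with each other and add. This gives the first claim. Applied in $B^+_{2^{-k}}$, together with the Poincaré and trace inequalities, it gives (3.2).

Testing instead with the truncations $(z_i-V_i-t)^+$ and $(V_i-z_i-t)^+$, $t>0$, which is admissible, and using Stampacchia's iteration, we get $|z-V|\le Cr\sup|g|$. We take $r=2^{-k}$ and estimate $V-\tilde V$ by (S4). This gives (3.3). ∎

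The next estimate follows Campanato's method; compare [JP].

**Lemma 3.2.** *There are $\varepsilon,C>0$, depending only on $d$, with the following property. Suppose that $A(x,0)=0$ and*

$$|A(x,p)-A(x,q)-(p-q)|\le\varepsilon|p-q|,\qquad|A(x,p)-A(y,p)|\le\varepsilon|x-y||p|.$$

*If $z$ is a solution in $B_1^+$ with flux $A(x,\nabla z)$, then $\|z\|_{C^{1,1/4}(B_{1/2}^+)}\le C\|z\|_{L^2(B_1^+)}$. The same holds for weak solutions in interior balls.*

*Proof. Step 1.* We show that, for every model solution $v$ and every constant $P$,

$$[\nabla v]_{C^{0,1/2}(B^+_{1/8})}\le C\|\nabla v-P\|_{L^2(B_1^+)}. \tag{3.4}$$

We treat the Signorini component. The Neumann one is simpler: testing with a cut-off bounds $|P_d|$, and tangential affine functions can be subtracted.

Normalize the right-hand norm to be $1$. Let $L=c+P\cdot x$ have the same mean as $v$, so that $\|v-L\|_{H^1}\le C$. Since $v\ge0$ on $B_1'$, we have $L\ge-C_0$ on $B'_{3/4}$. Hence $|P'|\le\frac43(c+C_0)$.

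Let $\chi$ be a radial cut-off. Testing with $v+\chi$ gives $P_d\le C$. Testing with $v\pm\chi v$ gives

$$-P_d\int_{B_1'}\chi v=-\int_{B_1^+}\nabla(v-L)\cdot\nabla(\chi v)\le C(1+|c|+|P|).$$

Since $\int_{B_1'}\chi v=c\int_{B_1'}\chi+O(1)$, it follows that $\min\{c,-P_d\}\le C$. If both $c$ and $-P_d$ are below a large constant $K$, then (3.4) follows from (S1). Two cases remain.

Suppose $c>K$, so that $|P_d|\le C$. Then $L_*=c+C_0+P'\cdot x'$ is a Signorini solution in $B^+_{3/4}$. By (S4), $|v-L_*|\le C$ in $B_{1/2}^+$, where $L_*\ge(c+C_0)/3$. For $K$ large we get $v>0$ on $B'_{1/2}$, and (3.4) is the Neumann estimate for $v-L_*$.

Suppose $-P_d>K$, so that $|c|+|P'|\le C$. Then $L_*=P_dx_d$ is a solution, and $|v-L_*|\le C_1$ in $B^+_{1/2}$. For $y\in B'_{1/4}$, the function $16C_1(|x'-y'|^2-(d-1)x_d^2)$ is a Signorini solution. For $K$ large it lies above $v$ on $y+\frac14S$. Hence $v(y)=0$, and (3.4) is the Dirichlet estimate for $v-L_*$.

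*Step 2.* Consider a half-ball $B_r^+(y)$ with $y_d=0$. Let $P$ be the mean of $\nabla z$ on it, and $\Phi(r)$ the mean square oscillation of $\nabla z$. With $Q=A(y,P)-P$ we have

$$A(x,\nabla z)=\nabla z+Q+\tilde g,\qquad|\tilde g|\le\varepsilon|\nabla z-P|+\varepsilon r|\nabla z| .$$

The tangential part of the constant $Q$ does not contribute to (3.1). Therefore $z+x_d\,Qe_d$ is a solution with defect $\tilde g$. Lemma 3.1 and (3.4) give, for $\tau\le\frac18$,

$$\Phi(\tau r)\le C(\tau^{1/2}+\varepsilon\tau^{-d/2})\Phi(r)+C\tau^{-d/2}\varepsilon r\Big(r^{-d}\int_{B_r^+(y)}|\nabla z|^2\Big)^{1/2}.$$

The same inequality holds in interior balls, by harmonic replacement. Fix $\tau$, and then $\varepsilon$, so that the first coefficient is at most $\tau^{1/3}$. Campanato's iteration and Caccioppoli's inequality conclude the proof. ∎

### 3.2. Solutions of finite order

**Lemma 3.3.** *Let $\ell=1$ and let $z$ solve (3.1) with $g=O(|x|^{s-1})$. Suppose that $\kappa=\operatorname{ord}z\in(1,s)$. Then $\kappa\in\Lambda_d$, and $b_k:=z^{[k]}$ satisfies*

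$$\frac{\|b_{k+1}\|}{\|b_k\|}\to2^{-\kappa},\qquad\operatorname{dist}\Big(\frac{b_k}{\|b_k\|},\mathcal K_\kappa\Big)\to0 .$$

*Proof.* By (3.2), $\|b_{k+1}-Rb_k\|\le C2^{-ks}$. By (3.3) with $\tilde V=0$, $\limsup\|b_k\|^{1/k}=2^{-\kappa}$. Set

$$q_k=\|b_{k+1}\|/\|b_k\|,\qquad\varepsilon_k=2^{-ks}/\|b_k\| .$$

Then (2.1) gives $q_k\le1+C\varepsilon_k$ and $(q_k-C\varepsilon_k)_+^2\le q_kq_{k+1}+C\varepsilon_k$.

Fix $\kappa<t<t'<s$. The sequence $\beta_k=2^{kt}\|b_k\|$ is unbounded and satisfies $\beta_{k+1}\le2^t\beta_k+C$. So there are arbitrarily large $n$ with $\beta_{n+1}\ge\beta_n\ge1$, and in particular $q_n\ge2^{-t}$.

As long as $q_j\ge2^{-t'}$ for $n\le j\le k$, we have $\varepsilon_k\le2^{-k(s-t')}$ and $q_{k+1}\ge q_k-C\varepsilon_k$. If $n$ is large, this induction never stops. Thus $q_k$ is bounded and is nondecreasing up to a summable error. So it converges, necessarily to $2^{-\kappa}$.

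Finally, $b_{k+1}/\|b_{k+1}\|=q_k^{-1}R(b_k/\|b_k\|)+o(1)$. Hence the normalized sequence is precompact, with limit points in $\mathcal A$. Every limit point $a$ satisfies $\|R^ia\|=2^{-i\kappa}$ for all $i\ge0$. By (S2), $a\in\mathcal K_\kappa$. ∎

### 3.3. Shadowing

The following proposition gives both directions of the correspondence.

**Proposition 3.4.** *Let $\bar z$ be a scalar function as in Lemma 3.3, with exponents $\kappa<s$, and let $\ell\in\{1,2\}$. Let $A(x,p)$ be continuous, with $A(x,0)=0$ and*

$$|A(x,p)-A(x,q)-(p-q)|\le C|x|^\alpha|p-q| .$$

*Suppose that $\kappa<\mu<\min\{s,\kappa+\alpha\}$, and that $\mu$ lies in one of the intervals $(m-\varepsilon_0,m)$ of Lemma 2.2. Then, in some half-ball, there is a solution $z$ with flux $A(x,\nabla z)$ such that*

$$\|z^{[k]}-\bar z^{[k]}\|\le C2^{-k\mu},\qquad\|z(2^{-k}\cdot)\|_{H^1(B_1^+)}\le C\|\bar z^{[k]}\| .$$

*Proof. Step 1: the splitting.* Let $b_k=\bar z^{[k]}$, and let $\varphi_k\in\mathcal K_\kappa$ be a closest point to $b_k/\|b_k\|$. Since $R\varphi_k=2^{-\kappa}\varphi_k$, Lemma 3.3 gives $\|\varphi_{k+1}-\varphi_k\|\to0$.

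The spectra of the nonnegative operators $T_k:=2^\mu T_{\varphi_k}$ avoid a fixed neighborhood of $1$. Let $P_k$ be the finite rank spectral projection of $T_k$ for the interval $(1,\infty)$, and let $Q_k=I-P_k$. By Lemma 2.1, $\|P_{k+1}-P_k\|\to0$. Put

$$L_k=P_{k+1}T_kP_k+Q_{k+1}T_kQ_k,\qquad\text{so that}\qquad\|L_k-T_k\|\to0 .$$

There is $\vartheta<1$ such that, for large $k$:

- $\|L_kQ_k\|\le\vartheta$;
- $L_k:\operatorname{Ran}P_k\to\operatorname{Ran}P_{k+1}$ has an inverse of norm at most $\vartheta$.

Set $\eta=(1-\vartheta)/5$. We will choose a small $\delta\in(0,\frac14)$ and then a large initial index $n$.

*Step 2: a finite dimensional family of solutions.* We take $n$ in a subsequence along which $\varphi_n$ converges, so that $P_n\to P_*$. Choose a linear map $I_*:\operatorname{Ran}P_*\to C_c^\infty(S)$ with $\|I_*\xi-\xi\|\le\frac14\|\xi\|$. For large $n$, the map $I_n=I_*(P_nI_*)^{-1}$ is defined on $\operatorname{Ran}P_n$ and satisfies

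$$P_nI_n\xi=\xi,\qquad\|I_n\xi\|\le3\|\xi\| .$$

Moreover, $I_n\xi$ has an extension vanishing on $B_1'$, with $H^1$ norm at most $C\|\xi\|$ and $C$ independent of $n$.

Let $\rho_k=\delta\|b_n\|2^{-(k-n)\mu}$ for $k\ge n$. Since $\mu>\kappa$, for large $n$ we have $\rho_k\le\delta\|b_k\|$.

For $\xi\in\operatorname{Ran}P_n$ with $\|\xi\|\le1$, let $z$ be the solution in $B^+_{2^{-n}}$ with flux $A(x,\nabla z)$ and with $z^{[n]}=b_n+\rho_nI_n\xi$. Since $A$ is Lipschitz and strongly monotone in $p$, this solution exists, is unique, and depends continuously on $\xi$ in $H^1$. Set

$$a_k=z^{[k]},\qquad y_k=\frac{a_k-b_k}{\rho_k},\qquad e_k=y_{k+1}-L_ky_k .$$

*Step 3: if $\|y_j\|\le2$ for $n\le j\le k$, then $\|e_k\|\le\eta$.* For these $j$ we have $\|a_j\|\le2\|b_j\|$. Let $E_j=\|\nabla(z(2^{-j}\cdot))\|_{L^2(B_1^+)}$.

By Lemma 3.1 and (S1), the rescaled energy of $\bar z$ at scale $2^{-n}$ is at most $C(\|b_{n-1}\|+2^{-ns})\le C\|b_n\|$. The energy estimate for $z$ then gives $E_n\le C\|b_n\|$. Again by Lemma 3.1 and (S1),

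$$E_{j+1}\le C\|a_j\|+C2^{-j\alpha}E_j .$$

For $n$ large, induction gives $E_j\le C\|b_j\|$ for $n\le j\le k$. So (3.2) yields $\|a_{k+1}-Ra_k\|\le C2^{-k\alpha}\|b_k\|$. Now write

$$e_k=\frac{(a_{k+1}-Ra_k)-(b_{k+1}-Rb_k)}{\rho_{k+1}}+\frac{Ra_k-Rb_k-T_{\varphi_k}(a_k-b_k)}{\rho_{k+1}}+(T_k-L_k)y_k .$$

By Lemma 2.1 and the homogeneity of $R$, the second term has norm at most $\eta/2$, provided $\delta$ is small and $n$ is large. This fixes $\delta$.

The first term is bounded by $C(2^{-k\alpha}\|b_k\|+2^{-ks})/\rho_k$. Since $\mu<\min\{s,\kappa+\alpha\}$, this bound decreases in $k\ge n$ when $n$ is large. Its value at $k=n$ tends to $0$ as $n\to\infty$. The third term also tends to $0$. So $\|e_k\|\le\eta$ for $n$ large.

*Step 4: choice of $\xi$.* Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_j=\chi(\max_{n\le i\le j}\|y_i\|)$. For $j\ge k$, let $G_{k,j}:\operatorname{Ran}P_{j+1}\to\operatorname{Ran}P_k$ be the inverse of $L_j\cdots L_k$. Its norm is at most $\vartheta^{j-k+1}$.

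By Step 3, the map

$$\xi\longmapsto-\sum_{j\ge n}\chi_j\,G_{n,j}P_{j+1}e_j$$

is continuous and takes values in the ball of radius $\frac15$. Let $\xi$ be a fixed point, given by Brouwer's theorem.

Suppose that $\chi_j=1$ for $n\le j<k$. Starting from $P_ny_n=\xi$ and using $y_{j+1}=L_jy_j+e_j$, we obtain

$$P_ky_k=-\sum_{j\ge k}\chi_j\,G_{k,j}P_{j+1}e_j,\qquad\|Q_ky_k\|\le\|I_n\xi\|+\frac{\eta}{1-\vartheta}\le\frac45 .$$

Hence $\|y_k\|\le\frac15+\frac45=1$, so that $\chi_k=1$. By induction, $\|y_k\|\le1$ for all $k\ge n$. Together with the bound on $E_k$ from Step 3, this is the claim. ∎

## 4. Theorem 1.1: proof via shadowing

Let $\mathbf F$ be a $C^{2,1}$ function near $0\in\mathbb R^{\ell\times d}$, with $\nabla\mathbf F(0)=0$ and $\nabla^2\mathbf F(0)=\mathrm{Id}$. Let $W$ be a smooth map with $\nabla W(0)=0$. We consider the flux

$$\mathbf A(x,p):=\nabla\mathbf F(\nabla W(x)+p)-\nabla\mathbf F(\nabla W(x))=:p+E(x,p)$$

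in two settings, each with its own exponent $\alpha_\kappa$:

- **(I)** $\ell=1$, $W\equiv0$ and $\alpha_\kappa:=\kappa-1$;
- **(II)** $\ell=2$ and $\alpha_\kappa:=\min\{1,\kappa-1\}$.

For small $x$, $y$ and $p$,

$$E(x,0)=0,\qquad|D_pE(x,p)|\le C(|\nabla W(x)|+|p|),\qquad|E(x,p)-E(y,p)|\le C|x-y||p|. \tag{4.1}$$

We denote by $\pi_t$ the nearest point projection onto $\{|p|\le t\}$.

### 4.1. The general correspondence

**Lemma 4.1.** *Let $z\in C^1$ be a solution with flux $\mathbf A(x,\nabla z)$. Suppose that $z(0)=0$, $\nabla z(0)=0$ and $\kappa=\operatorname{ord}z<\infty$. Then $\kappa>1$ and, for all $\varepsilon>0$ and $s<\kappa+\alpha_\kappa$,*

$$\|z(r\,\cdot)\|_{C^{1,1/4}(B_1^+)}=O(r^{\kappa-\varepsilon}),\qquad g=O(|x|^{s-1}). \tag{4.2}$$

*In setting (II), for every non-integer $s\in(\kappa,\kappa+\alpha_\kappa)$ we have $z_2=P+O(|x|^s)$. Here $P$ is a harmonic polynomial, even in $x_d$, of degree less than $s$.*

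*Proof.* Near the origin, the flux of $z$ equals $\nabla z+E(x,\pi_t\nabla z)$, with $t$ small and fixed. So Lemma 3.2 applies in small half-balls. It gives $z\in C^{1,1/4}$, hence $\kappa>1$, and it gives the first bound in (4.2). The second bound follows from (4.1).

In setting (II), the second component of (3.2) is a linear recursion with error $O(2^{-ks})$. Decompose $z_2^{[k]}$ along the Neumann eigenspaces, and let $c_{k,l}$ be its component of degree $l$. For $l<s$, the sequence $2^{kl}c_{k,l}$ converges, with error $O(2^{-k(s-l)})$. The sum of the components of degree greater than $s$ is $O(2^{-ks})$. The limits define $P$, and (3.3) gives the pointwise bound. ∎

**Proposition 4.2.** *For $\kappa\in\Lambda_d$ and $\mu\in(\kappa,\lfloor\kappa+\alpha_\kappa\rfloor)$, consider the relation*

$$z-v=O(|x|^\mu),\qquad\nabla z-\nabla v=O(|x|^{\kappa-1+\delta})\quad\text{for some }\delta>0, \tag{4.3}$$

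*where $v$ stands for $(v,0)$ if $\ell=2$.*

*(a) Let $z$ be as in Lemma 4.1. In setting (II), assume also that $\operatorname{ord}z_2>\kappa$. Then $\kappa\in\Lambda_d$, and for every such $\mu$ there is a Signorini solution $v$ of order $\kappa$ satisfying (4.3).*

*(b) Let $v$ be a Signorini solution of order $\kappa\in(1,\infty)$. Then $\kappa\in\Lambda_d$, and for every such $\mu$ there is a solution $z\in C^{1,1/4}$ with flux $\mathbf A(x,\nabla z)$ satisfying (4.3).*

*Proof.* Lemma 3.3, applied to $z_1$ in (a) and to $v$ in (b), gives $\kappa\in\Lambda_d$. So $\kappa=3/2$ or $\kappa\ge2$, and $m:=\lfloor\kappa+\alpha_\kappa\rfloor>\kappa$. In setting (II), $m=\lfloor\kappa\rfloor+1$. Increasing $\mu$, we may assume that $\mu\in(m-\varepsilon_0,m)$. Fix $s\in(\mu,m)$.

(a) By (4.2), Proposition 3.4 applies with $\ell=1$, $\bar z=z_1$ and $A(x,p)=p$. It gives a Signorini solution $v$ with $\|z_1^{[k]}-v^{[k]}\|=O(2^{-k\mu})$. By (3.3), $z_1-v=O(|x|^\mu)$, so $\operatorname{ord}v=\kappa$.

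In setting (II), the polynomial $P$ of Lemma 4.1 has degree less than $m$ and order greater than $\kappa$. So $P=0$ and $z_2=O(|x|^\mu)$.

The gradient bound follows by interpolation. Indeed, $(z-v)(r\,\cdot)$ is $O(r^\mu)$ in $C^0$ and $O(r^{\kappa-\varepsilon})$ in $C^{1,1/4}$, for every $\varepsilon>0$.

(b) Choose $\alpha<\alpha_\kappa$ with $\kappa+\alpha>\mu$, and set

$$A(x,p)=p+E(x,\pi_{|x|^\alpha}p).$$

By (4.1), Proposition 3.4 applies with $\bar z=v$. Let $z$ be the solution it provides.

On the half-annulus $\{r\le|x|\le8r\}$, rescaled to unit size, $A$ satisfies the hypotheses of Lemma 3.2 with a constant that tends to $0$ as $r\to0$. Hence the $C^{1,1/4}$ norm of $z(r\,\cdot)$ on $\{2\le|x|\le4\}$ is $O(r^{\kappa-\varepsilon})$ for every $\varepsilon>0$.

Since $\kappa\ge3/2$, the map $z$ is $C^{1,1/4}$ up to the origin, and $|\nabla z|=O(|x|^{\kappa-1-\varepsilon})$. As $\alpha<\kappa-1$, the truncation is inactive near $0$. So the flux of $z$ is $\mathbf A(x,\nabla z)$, and (4.2) holds. Now (4.3) follows from (3.3) and interpolation, as in (a). ∎

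### 4.2. Finiteness of the order

Unique continuation results of the following type were first obtained, through a frequency function, in [FSV1]. We give a short proof for $C^{2,1}$ nonlinearities, based on Borel's growth lemma.

**Lemma 4.3.** *If $U$ solves (1.1) and $\operatorname{ord}U=\infty$, then $U\equiv0$ near the origin.*

*Proof.* Suppose not. Then $L(t):=-\log\|U\|_{L^2(B^+_{e^{-t}})}$ is finite and nondecreasing, and $L(t)/t\to\infty$.

There are arbitrarily large $t_0$ such that $L(t_0+2\tau)\le L(t_0)+1$, where $\tau=\frac12L(t_0)^{-2}$. Otherwise, iterating $t\mapsto t+L(t)^{-2}$ would make $L$ infinite at a finite point. Put

$$t_j=t_0+j\tau,\qquad r_j=e^{-t_j},\qquad\Delta_j=L(t_{j+1})-L(t_j).$$

Lemma 3.2, in balls of radius comparable to $\tau r_j$, gives $|\nabla U|\le C(\tau r_j)^{-1-d/2}e^{-L(t_j)}$ in $B^+_{r_{j+1}}$. The defect of $U$ is $O(|\nabla U|^2)$. So the Signorini solution $V$ with the same trace as $U$ on $r_{j+1}S$ satisfies

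$$\|U-V\|_{L^2(B^+_{r_{j+1}})}\le C\varepsilon_je^{-L(t_j)},\qquad\varepsilon_j:=(\tau r_j)^{-2-d}e^{-L(t_j)} .$$

By (S2), and since sums of log-convex functions are log-convex, $\log\|V\|_{L^2(B_r^+)}$ is convex in $\log r$. Therefore, if $\Delta_j,\Delta_{j+1}\le2$ and $\varepsilon_j$ is small, then

$$\Delta_{j+2}\le\Delta_{j+1}+C\varepsilon_j .$$

For large $t_0$ we have $L(t)\ge2(d+3)t$ for all $t\ge t_0$. Hence $\sum_j\varepsilon_j\le C\tau^{-3-d}e^{-L(t_0)/2}$, which tends to $0$ as $t_0\to\infty$.

Since $\Delta_0,\Delta_1\le1$, induction gives $\Delta_j\le2$ for all $j$. So $L$ grows at most linearly, a contradiction. ∎

*Proof of Theorem 1.1.* For $C^1$ functions, (1.1) is equivalent to (3.1) with flux $\nabla\mathcal F(\nabla U)$. The theorem follows from Lemma 4.3 and Proposition 4.2 in setting (I). ∎

## 5. Theorems 1.3 and 1.4: proof via the hodograph transform

### 5.1. The hodograph transform

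Let $u$ be as in Section 1.3, with $\sigma(0)=0$. For small $x'$ and $y\ge0$, define $w_\pm$ by

$$u\big(x',\pm(y+w_\pm(x',y))\big)=\pm\sqrt{\lambda_\pm}\,y,\qquad w_\pm(x',0)=\pm f_\pm(x').$$

These functions are $C^1$, and vanish at the origin together with their gradients. Let

$$\mathcal F(p)=\frac{|p|^2}{2(1+p_d)} .$$

As in [DSV2, Section 3], $u$ is harmonic in its two phases if and only if $\operatorname{div}\nabla\mathcal F(\nabla w_\pm)=0$. At corresponding points,

$$|\nabla u|^2=\lambda_\pm\frac{1+|\nabla'w_\pm|^2}{(1+\partial_dw_\pm)^2}=\lambda_\pm\big(1-2\mathcal F_d(\nabla w_\pm)\big). \tag{5.1}$$

We introduce $w=(w_1,w_2)$ and $\mathbf F$ by

$$w_1=w_++w_-,\qquad w_2=\frac{\lambda_+w_+-\lambda_-w_-}{\sqrt{\lambda_+\lambda_-}},\qquad\mathbf F(\nabla w)=\frac{\lambda_+\mathcal F(\nabla w_+)+\lambda_-\mathcal F(\nabla w_-)}{\lambda_*}.$$

Then $\nabla\mathbf F(0)=0$ and $\nabla^2\mathbf F(0)=\mathrm{Id}$. By (5.1), the equation for $u$ and the conditions (1.5) hold exactly when $w$ solves (3.1) with flux $X=\nabla\mathbf F(\nabla w)$. On $\{y=0\}$,

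$$f_\pm=\frac{\sqrt{\lambda_+\lambda_-}}{\lambda}\,w_2\pm\frac{\lambda_\mp}{\lambda}\,w_1,\qquad\sigma=-2\lambda_*X_{1,d}. \tag{5.2}$$

The construction is reversible. Given a $C^1$ solution $w$ with $w(0)=0$ and $\nabla w(0)=0$, we invert the two maps $y\mapsto\pm(y+w_\pm)$ and set $u=0$ between the two graphs.

### 5.2. The solutions are minimizers

We use a calibration in the sense of [ABD], built from the vertical translates of $u$.

**Lemma 5.1.** *Every $u$ obtained in this way minimizes $J$ in a small ball $B_r$.*

*Proof.* For small $x'$ and $0<|t|<h$, let $\xi(x',t)$ be the gradient of $u$ at the point above $x'$ where $u=t$. Put $\lambda(t)=\lambda_\pm$ for $\pm t>0$, and $\lambda(0)=0$. Define

$$q(x',t)=|\xi(x',t)|^2-\lambda(t)\quad\text{for }t\ne0,\qquad q(x',0)=\sigma(x').$$

By (1.5), $q$ is continuous. Differentiating $\nabla u=\xi(x',u)$ and using $\Delta u=0$, we get $2\operatorname{div}_{x'}\xi'+\partial_tq=0$ for $t\ne0$. So $\Xi(x',t)=2\int_0^t\xi(x',s)\,ds$ satisfies $\operatorname{div}_{x'}\Xi'=\sigma-q$ in the sense of distributions.

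Choose $r$ so that $\sup_{B_r}|u|<h$. Let $\tilde u\in u+H_0^1(B_r)$. Since truncation decreases $J$, we may assume $|\tilde u|\le\sup_{B_r}|u|$. Almost everywhere,

$$|\nabla\tilde u|^2+\lambda(\tilde u)\ge2\xi(x',\tilde u)\cdot\nabla\tilde u-q(x',\tilde u), \tag{5.3}$$

where the product is read as $0$ on $\{\tilde u=0\}$. Indeed, (5.3) says that $|\nabla\tilde u-\xi|^2\ge0$ where $\tilde u\ne0$, and that $\sigma\ge0$ where $\tilde u=0$. For $\tilde u=u$ equality holds a.e., because $\sigma=0$ where $f_+>f_-$.

Mollify $\xi$, $q$ and $\sigma$ in $x'$. The right-hand side of (5.3) then becomes $\operatorname{div}[\Xi(x',\tilde u)]-\sigma$, whose integral depends only on the trace of $\tilde u$. The mollifications converge uniformly, so this property persists in the limit. Hence $J(\tilde u)\ge J(u)$. ∎

### 5.3. Proof of Theorem 1.3

The hodograph transform $U=w_+$ of a solution of (1.3), with $\lambda_+=1$, solves (1.1). On $\{y=0\}$ we have $f=U$ and $\sigma=-2\mathcal F_d(\nabla U)$. The transform is reversible, so Theorem 1.1 gives (1.4) in both directions.

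We check that $\kappa=\operatorname{ord}U$ equals $\min\{\operatorname{ord}f,1+\operatorname{ord}\sigma\}$. By (1.4), this minimum is at least $\kappa$. Suppose it were larger. Then, for some $\delta'>0$, we would have $v=O(|x'|^{\kappa+\delta'})$ and $\partial_dv=O(|x'|^{\kappa-1+\delta'})$ on $\{x_d=0\}$. By Lemma 3.3, $\|v^{[k]}\|=2^{-k(\kappa+o(1))}$. So a blow-up $\varphi\in\mathcal K_\kappa$ of $v$ would have zero Cauchy data, which is impossible.

Finally, the odd reflection of $u$ solves the two-phase problem with $\lambda_\pm=1$. Lemma 5.1, applied to odd competitors, gives the minimality in (b). ∎

### 5.4. Proof of Theorem 1.4

We compare $w$ with exact analytic solutions; the Cauchy–Kovalevskaya theorem is used in a similar way in [FSV1].

Let $p$ be analytic, with $p(0)=|\nabla p(0)|=0$. Let $W_\pm$ be the analytic solutions of $\operatorname{div}\nabla\mathcal F(\nabla W_\pm)=0$ with

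$$W_\pm=\pm p,\qquad\partial_dW_\pm=\sqrt{1+|\nabla p|^2}-1\qquad\text{on }\{y=0\}.$$

Let $W^p$ be the corresponding pair in the coordinates $(w_1,w_2)$. Then $\nabla W^p(0)=0$, and on $\{y=0\}$

$$W_1^p=0,\qquad W_2^p=\frac{\lambda\,p}{\sqrt{\lambda_+\lambda_-}},\qquad\nabla\mathbf F(\nabla W^p)e_d=0 .$$

Hence $w$ is a solution with flux $\nabla\mathbf F(\nabla w)$ if and only if $z^p:=w-W^p$ is a solution with flux $\mathbf A(x,\nabla z^p)$, in setting (II) with $W=W^p$. By (5.2) and (4.2), the relation (4.3) for $z^p$ implies (1.6).

Part (b) now follows from Proposition 4.2 (b) and Lemma 5.1.

For part (a), we have to find the polynomial $p$. For every $p$ we have $z_1^p=f_+-f_-$ and $|\sigma|\le C|\nabla z^p|$ on $\{y=0\}$. By Lemma 3.2, this implies

$$\kappa_p:=\operatorname{ord}z^p\le\kappa<\infty .$$

We start from $p=0$, and stop as soon as $\operatorname{ord}z_2^p>\kappa_p$.

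If this condition fails, Lemma 4.1 shows that $\kappa_p=j$ is an integer, $j\ge2$, and that $z_2^p=P+O(|x|^{j+1/2})$. Here $P\ne0$ is an even harmonic polynomial, homogeneous of degree $j$. Set

$$\tilde p=p+\frac{\sqrt{\lambda_+\lambda_-}}{\lambda}\,P(x',0),\qquad Y=W^{\tilde p}-W^p .$$

The analytic map $Y$ solves a linear system $\operatorname{div}(B\nabla Y)=0$ with $B=\mathrm{Id}+O(|x|)$. On $\{y=0\}$ it satisfies $(B\nabla Y)e_d=0$ and $Y=(0,P)$.

The lowest homogeneous term of $Y$ is therefore harmonic and has zero normal derivative. Its trace cannot vanish, so this term is $(0,P)$. It follows that

$$\kappa_{\tilde p}\ge j,\qquad\operatorname{ord}z_2^{\tilde p}>j .$$

So either the procedure stops at $\tilde p$, or $\kappa_{\tilde p}>j$. The corrections occur at increasing integers, none larger than $\kappa$. Thus the procedure stops after finitely many steps.

For the final $p$, Proposition 4.2 (a) gives (1.6) with $\kappa_p$ in place of $\kappa$. The blow-up argument of Section 5.3 shows that $\kappa_p=\kappa$. ∎

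### 5.5. Proofs of the corollaries

*Proof of Corollary 1.5.* Every finite order lies in $\Lambda_d$, by Theorem 1.4 (a). Every element of $\Lambda_d$ occurs, by Theorem 1.4 (b) applied to a homogeneous solution $\varphi$.

Franceschini and Savin proved that $\Lambda_d\cap(2n,2n+1)=\emptyset$ [FS1]. For each odd $n$, they also constructed a homogeneous solution in $\mathbb R^3$ of degree $\kappa_n\in(n,n+1)$, with $\kappa_n-n\to1$ as $n\to\infty$ [FS2]. Adding variables, we get $\kappa_n\in\Lambda_d$ for all $d\ge3$. For large $n$, $\kappa_n\notin\frac12\mathbb N$.

A homogeneous solution of non-integer degree has $N_\varphi\ne\emptyset$. By (1.6), $f_+>f_-$ along each ray of $N_\varphi$, near the origin. So the origin is a branch point. ∎

*Proof of Corollary 1.6.* For these values of $\kappa$, a Signorini solution of order $\kappa$ satisfies $v=\varphi+o(|x|^\kappa)$, with $\varphi\ne0$ homogeneous of degree $\kappa$. See [GPS] for $\kappa=3/2$, [GP] for even $\kappa$, and [FRS, SY] for odd $\kappa$. By (S1), the expansion can be differentiated once. We insert it in (1.6). The function $\varphi$ is unique because it is determined by its Cauchy data. ∎

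### 5.6. Remarks on the scope of the results

The correspondence is asymptotic. By (1.2), (1.4) and (1.6), the nonlinear and the linear solution have the same blow-ups. Unlike in the planar theory, their contact sets are not identified exactly.

We have not excluded two-phase branch points of infinite order. The proof of Lemma 4.3 needs a defect that is quadratic in the solution. In setting (II), the curvature of the interface contributes a linear term.
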